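\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spa}{Spa}

\begin{document}

\title[Torsion cohomology below the real rank]{The torsion cohomology of compact Shimura varieties below the real rank}
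\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that, for a cocompact arithmetic lattice in a simple Lie group of Hermitian type, the adelic group acts through a finite quotient on the mod $\ell$ cohomology of the congruence tower in all degrees below the real rank. In these degrees, completed homology is finitely generated over $\Z_p$ for every prime $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the cohomology of compact Shimura varieties in low degrees, with torsion coefficients and at arbitrary level. Let $F$ be a totally real field, with finite adeles $\A_f$, and let $G$ be an anisotropic, simply connected, absolutely almost simple group over $F$. Assume that the symmetric space $\mathcal{D}$ of $G(F\otimes\mathbb{R})$ is Hermitian, of complex dimension $d>0$. For a neat compact open subgroup $K\subset G(\A_f)$, we have the connected smooth projective variety
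\[
X_K=G(F)\backslash \mathcal{D}\times G(\A_f)/K=(G(F)\cap K)\backslash \mathcal{D}\ .
\]
The main case is that $G(F\otimes\mathbb{R})$ has one noncompact factor. We attach an integer $r$ to this factor:
\[
\begin{array}{c|cccccc}
 & \mathrm{SU}(a,b) & \mathrm{Sp}_{2g}(\mathbb{R}) & \mathrm{Spin}(2,n) & \mathrm{Spin}^{\ast}(2n) & E_{6(-14)} & E_{7(-25)}\\ \hline
\text{real rank} & \min(a,b) & g & 2 & \lfloor n/2\rfloor & 2 & 3\\
r & \min(a,b) & g & 2 & n-2 & 4 & 6
\end{array}
\]
Here $n\geq 3$ for $\mathrm{Spin}(2,n)$ and $n\geq 4$ for $\mathrm{Spin}^{\ast}(2n)$. Thus $r$ is at least the real rank. If there are several noncompact factors, $r$ denotes the largest of the corresponding numbers.

Below the real rank, $H^i(X_K,\mathbb{C})$ does not depend on $K$, by Matsushima's formula and the vanishing theorems of Borel--Wallach and Zuckerman, \cite{BW}, \cite{Zuckerman}. This fails for $H^i(X_K,\F_\ell)$, which receives classes from the profinite group $K$. These classes die in the limit over $K$, and the natural problem is whether the action of $G(\A_f)$ on the limit is essentially trivial. In degree one, the limit is the group of homomorphisms from the congruence kernel to $\F_\ell$, so this is a version of the congruence subgroup problem in higher degrees.

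For a rational prime $p$, put $G_p=G(F\otimes\Q_p)$. If $K=\prod_pK_p$ and $\Sigma$ is a set of primes, put
\[
H^i_\Sigma(K,\F_\ell)=\varinjlim_{K'} H^i(X_{K'},\F_\ell)\ ,
\]
where $K'$ runs through the open subgroups of $K$ containing $K^\Sigma=\prod_{p\notin\Sigma}K_p$. This is a smooth representation of $G_p$ for each $p\in\Sigma$. We start with the tower at one prime.

\begin{thmA} Let $p$ and $\ell$ be any primes, possibly equal, and let $i<r$. Then $H^i_{\{p\}}(K,\F_\ell)$ is finite. In particular, the completed homology
\[
\widetilde{H}_i(K^p,\Z_p)=\varprojlim_{K'_p} H_i(X_{K^pK'_p},\Z_p)
\]
is a finitely generated $\Z_p$-module.
\end{thmA}

There is no hypothesis on $G_p$, which may be ramified or even compact, and $X_K$ need not be of abelian type. This allows us to pass to the full tower.

\begin{thmB} There is an open normal subgroup of finite index in $G(\A_f)$ which acts trivially on
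\[
\varinjlim_K H^i(X_K,\F_\ell)
\]
for all primes $\ell$ and all $i<r$. It contains $G(F_v)$ for every finite place $v$ at which $G$ is isotropic. If there are no other finite places, for example if $G$ is not of type $A$, then all of $G(\A_f)$ acts trivially.
\end{thmB}

\begin{rem} The range is optimal for $\mathrm{SU}(a,b)$. For the unitary groups of hermitian forms over CM fields, theta series show that the Betti numbers in degree $\min(a,b)$ are unbounded, cf. \cite{BW}, Chapter VIII, and \cite{CM}. With several noncompact factors, one expects the theorems to hold below the sum of their ranks. We do not prove this.
\end{rem}

At finite level, it follows that the only Hecke eigenvalues in these degrees are those of the trivial representation, and that the cohomology hardly grows.

\begin{thmC} Let $K=\prod_wK_w$ be neat, and let $v\nmid\ell$ be a finite place such that $K_v$ is hyperspecial. Let $T$ be the Hecke operator of a double coset $K_vgK_v$. Then
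\[
(T-\deg T)^{i+1}=0\quad\text{on}\quad H^i(X_K,\F_\ell)
\]
for all $i<r$.
\end{thmC}

\begin{thmD} Fix a sufficiently small $K=\prod_pK_p$ and a prime $\ell$. There is a constant $c$ such that
\[
\dim H^i(X_{K'},\F_\ell)\leq c\,|\Sigma|^{2i}
\]
for all $i<r$, all finite nonempty sets of primes $\Sigma$ and all open subgroups $K'\subset K$ containing $K^\Sigma$.
\end{thmD}

In other words, the mod $\ell$ Betti numbers are bounded by a polynomial in the number of primes dividing the level.

The model for Theorems A, B and C is the work of Calegari and Emerton, \cite{CEHecke}. They prove that the completed homology of $\mathrm{SL}_n(\Z)$ stabilizes, and that Hecke operators act trivially, when $n$ is large compared with the degree. Their method belongs to the theory of homological stability. Concerning Theorem D, Abert, Bergeron, Fr\k{a}czyk and Gaboriau, \cite{ABFG}, prove sublinear growth of homology in degrees below the rational rank. This range is empty for cocompact lattices. Fr\k{a}czyk, \cite{Fraczyk}, proves sublinear growth of $H_1(\,\cdot\,,\F_2)$ for torsion-free lattices in simple groups of higher rank.

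For Shimura varieties, completed cohomology vanishes above the middle degree, by Scholze, \cite{ScholzeTorsion}, Hansen--Johansson, \cite{HJ}, Rodr\'iguez Camargo, \cite{RC2}, and He, \cite{He}. By duality, \cite{CESurvey}, $\widetilde{H}_i$ then has codimension at least $d-i$ over the Iwasawa algebra. Theorem A says that for $i<r$ the codimension is at least $\dim G_p$. For $\ell\neq p$, vanishing theorems of the kind proved by Caraiani and Scholze, \cite{CS}, exclude the generic Hecke eigenvalues, while Theorem C excludes all eigenvalues but one. The closest results to ours are those of Lan--Pan, \cite{LP}, and Pan, \cite{PanHilbert}, who constrain the action of the enveloping algebra on locally analytic vectors below the middle degree. They concern cohomology with $p$ inverted and do not see torsion classes. We know of no earlier result like Theorems A--D that applies to all cocompact Hermitian lattices, such as those defined by division algebras or by exceptional groups.

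The proof is a local computation at the prime $p$ which divides the level. Its outline is that of the generic vanishing theorem of Green and Lazarsfeld, \cite{GL}, where the cohomology of a line bundle is controlled by the zeros of a one-form. Let $\chi$ be a character of a deep congruence subgroup of $G_p$. It has a direction $\xi$ in the dual of the Lie algebra, and the geometric Sen morphism turns $\xi$ into a one-form on the $p$-adic analytic tower. Where this form does not vanish, the local system $\chi$ has no cohomology on small polydiscs of a suitable radius. The zeros of the form are pulled back from a subvariety of codimension at least $r$ in the flag variety. We avoid them by a complete intersection and apply the weak Lefschetz theorem. If $\ell=p$, we use families of characters with values in perfectoid rings of characteristic $p$, and vanishing is replaced by a bound on the exponent of the cohomology. The complete intersection depends on $\xi$. To cope with this, we blow up the Iwasawa algebra and take strict transforms of modules.

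The paper is arranged as follows. Sections 2 and 3 contain the facts on flag varieties and on the Sen morphism that we need, and Section 4 constructs the complete intersections. The main local computations occupy Sections 5 to 7: we determine the monodromy of the tower on a small polydisc, and then the cohomology of the resulting local systems. They are combined into a vanishing theorem in Section 8. Section 9 deals with Iwasawa modules. We prove Theorem A in Section 10, and Theorems B, C and D in Section 11.

{\bf Notation}. We write $C=\mathbb{C}_p$, and $C'$ for a complete algebraically closed extension of $C$. For tilting and almost mathematics we follow \cite{ScholzePerf}. Fix a compatible system of primitive $p$-power roots of unity $\epsilon\in C^\flat$, which identifies $\Z_p(1)$ with $\Z_p$. A unit $u$ on a connected rigid space over $C'$ then has a Kummer character $\kappa(u):\pi_1\to\Z_p$.

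\section{Zeros of vector fields on the flag variety}

Let $\mathfrak{h}$ be a simple Lie algebra over $C$, and let $Y$ be the variety of maximal parabolic subalgebras $\mathfrak{p}_y$ of the type given by a simple root $\alpha$. Let $\fn_y$ be the nilradical of $\mathfrak{p}_y$. For $\xi\in\mathfrak{h}^\ast$, put
\[
Z(\xi)=\{y\in Y\mid \xi(\fn_y)=0\}\ .
\]
Let $r(\alpha)$ be the distance from $\alpha$ to the affine vertex in the extended Dynkin diagram. It is invariant under the opposition involution. For the compact duals of the irreducible Hermitian symmetric spaces, the diagrams give the numbers $r$ in the table of the introduction.

\begin{lem}\label{Zeros} If $\xi\neq0$, then $Z(\xi)$ has codimension at least $r(\alpha)$.
\end{lem}

\begin{proof} Identify $\mathfrak{h}^\ast$ with $\mathfrak{h}$ by the Killing form, so that $Z(\xi)=\{y\mid\xi\in\mathfrak{p}_y\}$. Its dimension is an invariant upper semicontinuous function on $\mathbb{P}(\mathfrak{h})$. Every orbit closure contains the line of the highest root $\tilde\alpha$, so we may assume that $\xi$ spans this line. Then $Z(\xi)$ is stable under the Borel subgroup $B$.

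Choose the base point $y_0\in Y$ fixed by the opposite Borel subgroup. The $B$-orbits are the $Bwy_0$, where $w$ has minimal length modulo the Weyl group of the Levi subgroup, and the codimension of $Bwy_0$ is the length of $w$. As $y_0\notin Z(\xi)$, such an orbit lies in $Z(\xi)$ only if $w^{-1}\tilde\alpha\neq\tilde\alpha$. In that case the support of $w$ contains a simple root adjacent to the affine vertex. By minimality of $w$, every connected component of its support contains $\alpha$. Hence the support has at least $r(\alpha)$ elements.
\end{proof}

\section{The Hodge--Tate period map and the Sen morphism}

Until Section 10, we fix $p$ and $K^p$. Let $\fg$ be the Lie algebra of $G_p$ and $h=\dim_{\Q_p}\fg$. Choose a small lattice $\fk\subset\fg$ with $[\fk,\fk]\subset p^2\fk$, and a basis $e_1,\ldots,e_h$ of $\fk$. The groups $K(n)=\exp(p^n\fk)$, $n\geq0$, are uniform pro-$p$ groups. For $m\leq n$, the quotient $K(n)/K(n+m)$ is a free $\Z/p^m$-module with basis
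\[
g_j=\exp(p^ne_j)\ ,\quad j=1,\ldots,h\ .
\]
Put $X_n=X_{K^pK(n)}$.

An isomorphism $\iota:\mathbb{C}\to C$ lets us regard $X_n$ as an adic space over $C$, and $X_\infty=\varprojlim X_n$ as a pro-\'etale $K(0)$-torsor over $X_0$. The cohomology of a torsion local system on $X_n$ can be computed in the \'etale topology of this adic space, for any $\iota$. We shall have to use several choices of $\iota$.

We have $\fg\otimes C=\bigoplus_{\sigma:F\to C}\fg_\sigma$. The flag variety of the Shimura datum is the product $Y=\prod Y_\sigma$ over those $\sigma$ for which $G$ is noncompact at $\iota^{-1}\sigma$. It has dimension $d$, and the nilradicals $\fn_y$ form an equivariant subbundle $\fn\cong\Omega^1_Y$ of $\fg\otimes\cO_Y$. Define $Z(\xi)\subset Y$ for $\xi\in\fg^\ast\otimes C$ as before.

\begin{cor}\label{ChoiceIota} For every $\xi\neq0$ there is an $\iota$ such that $\dim Z(\xi)\leq d-r$.
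\end{cor}

\begin{proof} Choose $\sigma$ such that $\xi$ is nonzero on $\fg_\sigma$, and $\iota$ such that $\iota^{-1}\sigma$ is a real place which realizes $r$. Now apply Lemma \ref{Zeros}.
\end{proof}

Let $\mathbb{L}$ be the local system on $X_0$ attached to the adjoint representation on $\fk$. On $X_\infty$ it has the basis $e=(e_1,\ldots,e_h)$.

\begin{thm}\label{Sen} There are a $K(0)$-equivariant map $\pi:X_\infty\to Y$ and a $K(0)$-equivariant morphism
\[
\theta:T_{X_0}\otimes\widehat{\cO}\longrightarrow\fg\otimes\widehat{\cO}
\]
on $X_\infty$ with the following properties.

\emph{(i)} The morphism $\theta$ is an isomorphism onto $\pi^\ast\fn$.

\emph{(ii)} The space $X_0$ is covered by affinoids $V$ with toric coordinates $T_1,\ldots,T_d$ for which the following holds. Let $\widetilde{V}\to V$ be the $\Z_p^d$-torsor of $p$-power roots of the $T_\nu$, and let $\partial_\nu=T_\nu\,\partial/\partial T_\nu$. There are an open subgroup $\Delta\subset\Z_p^d$, a basis $e'$ of $\mathbb{L}\otimes\widehat{\cO}$ on $\widetilde{V}$ and commuting matrices $\Theta_\nu$ over $\cO(\widetilde{V}/\Delta)$ such that
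\[
\gamma e'=e'\exp\Big(\sum\nolimits_\nu\gamma_\nu\Theta_\nu\Big)\quad\text{for }\gamma\in\Delta\ .
\]
If $e'=eA$ on $X_\infty\times_{X_0}\widetilde{V}$, then $\ad\theta(\partial_\nu)=A\Theta_\nu A^{-1}$.
\end{thm}

\begin{proof} The map $\pi$ is the Hodge--Tate period map of \cite{ScholzeTorsion}, which exists for all Shimura varieties by \cite{DLLZ}, cf. \cite{RC2}. Up to sign, $\theta$ is the geometric Sen morphism, and (ii) is its construction, cf. \cite{RC1}, Theorems 3.3.2 and 3.3.4. Part (i) is due to Pan for modular curves, \cite{Pan}, and is \cite{RC2}, Theorem 1.1.4, in general. These results apply because $X_0$ is finite \'etale over a Shimura variety for the adjoint group, and $X_\infty$ is pulled back from the tower over that variety.
\end{proof}

We call the affinoids $V$ in (ii) \emph{charts}.

\section{Complete intersections}

Let $\mathbb{S}$ be the rigid space over $C$ of all linear forms $\xi$ on $\fg$ with $\max_j|\xi(e_j)|=1$. We write $\xi_j=\xi(e_j)$.

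\begin{definition}\label{Good} An affinoid open subset $\Xi\subset\mathbb{S}$ is \emph{good} if there are an isomorphism $\iota$, an integer $n_0$, a closed subvariety $W\subset X_{n_0}$ and a quasicompact open subset $U$ of the adic space $X_{n_0}$, containing $W$, with the following properties.

\emph{(a)} The complement of $W$ is a union of $d-r+1$ affine Zariski open subsets.

\emph{(b)} For every affinoid open $U'\subset U$ lying over a chart, there is a $\delta>0$ such that
\[
\max_\nu|\xi(\theta_{\tilde x}(\partial_\nu))|\geq\delta
\]
for all $C'$, all $\xi\in\Xi(C')$ and all $\tilde x\in X_\infty(C')$ above $U'$.
\end{definition}

\begin{prop}\label{Cover} The space $\mathbb{S}$ is a finite union of good affinoids.
\end{prop}

\begin{proof} Fix $\iota$ for the moment. The line bundle $\mathcal{A}=\omega_Y^{-1}$ is very ample. Choose a basis $\sigma_1,\ldots,\sigma_q$ of its sections, and define a metric by $|s|=\min_b|s/\sigma_b|$. The canonical bundle $\omega$ of $X_n$ is ample, and Theorem \ref{Sen}(i) gives an equivariant isomorphism $\pi^\ast\mathcal{A}\cong\omega\otimes\widehat{\cO}$. The next lemma is a form of Scholze's construction of Hasse invariants at deep level, \cite{ScholzeTorsion}, which does not require $X_\infty$ to be perfectoid.

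\begin{lem}\label{Approx} Let $s\in H^0(Y,\mathcal{A})$ and $\beta\in C^\times$. For large $n$, some positive power of $\omega$ has a section on $X_n$ whose zeros in $X_\infty$ lie in $\pi^{-1}(\{|s|\leq|\beta|\})$.
\end{lem}

\begin{proof} Put $\sigma_0=s/\beta$, and let $\|\cdot\|$ be the metric on $\pi^\ast\mathcal{A}$ with $\max_{0\leq b\leq q}\|\sigma_b\|=1$. Take $n$ so large that $K(n)$ acts trivially modulo $p^4$ on the $\cO_C$-lattice spanned by $\sigma_0,\ldots,\sigma_q$.

Let $x\in X_n$, with completed residue field $k$, and lift the rank one generization of $x$ to a geometric point $\tilde x$ of $X_\infty$. The Galois group of $k$ moves $\tilde x$ by elements of $K(n)$. It therefore moves $\sigma_b(\tilde x)$ by at most $|p|^4$. By Ax's theorem, \cite{Ax}, $\sigma_b(\tilde x)$ is within $|p|^{4-p/(p-1)^2}\leq|p|^2$ of a $k$-rational vector. Approximate this vector by a section $\tau_b$ of $\omega$ near $x$. The inequality
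\[
\|\tau_b-\sigma_b\|\leq|p|
\]
defines a $K(n)$-stable open set containing the fibre over $x$, and so it holds above a neighborhood of $x$. The $\tau_b$ generate an invertible $\cO^+$-submodule $\omega^+\subset\omega$ on the analytic site of $X_n$ which is independent of the choices. They glue to global sections $\bar\sigma_b$ of $\omega^+/p$ which generate this sheaf.

These data are defined on a flat formal model $\mathfrak{X}$ of $X_n$, which we may take to be an admissible blow-up of the model given by a pluricanonical embedding. Thus we have a line bundle $\mathcal{L}$ on $\mathfrak{X}$ extending $\omega$, with sections $\bar\sigma_b$ generating $\mathcal{L}/p$, and an ample line bundle $\mathcal{H}$ extending some power $\omega^a$. On the special fibre, $\mathcal{L}$ is nef. By Fujita's theorem, \cite{Fujita}, after replacing $\mathcal{H}$ by a power, the bundles $\mathcal{L}^k\otimes\mathcal{H}$, $k\geq0$, have no higher cohomology on the special fibre. By cohomology and base change, the same holds on $\mathfrak{X}$. There are maps $\mathcal{L}^a\to\mathcal{H}\to\mathcal{L}^a$ with composite $p^c$ for some $c$. Hence $p^c$ kills $H^1(\mathfrak{X},\mathcal{L}^k)$ for all $k\geq a$.

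The section $\bar\sigma_0^{p^m}$ lifts to $\mathcal{L}^{p^m}/p^{m+1}$. Its obstruction class in $H^1(\mathfrak{X},\mathcal{L}^{p^m})$ is therefore divisible by $p^m$, and vanishes for large $m$. Let $f\in H^0(\mathfrak{X},\mathcal{L}^{p^m})$ be a lift. At a zero of $f$ we have $\|\sigma_0\|<1$, whence $|s|\leq|\beta|$.
\end{proof}

Let $0\neq\xi\in\fg^\ast\otimes C$. By Corollary \ref{ChoiceIota}, there are $\iota$ and sections $s_1,\ldots,s_{d-r+1}$ of $\mathcal{A}$ without common zero on $Z(\xi)$. As $Y$ is proper, the same sections work on a Zariski open neighborhood of $\xi$. The space $\mathbb{S}$ is quasicompact, so it suffices to show that any affinoid $\Xi\subset\mathbb{S}$ inside such a neighborhood is good.

On the quasicompact space $\{(y,\xi)\in Y\times\Xi\mid y\in Z(\xi)\}$, the function $\max_a|s_a(y)|$ is bounded away from zero. Hence for small $\beta$, the set $Y'=\{|s_a|\leq|\beta|\text{ for all }a\}$ meets no $Z(\xi)$ with $\xi\in\Xi$. By quasicompactness again, the norm of $\xi|_{\fn_y}$ is bounded away from zero on $Y'\times\Xi$. The quasicompact open set $\pi^{-1}(Y')$ is the preimage of some $U\subset X_{n_0}$. It satisfies (b), because the inverse of the isomorphism in Theorem \ref{Sen}(i) is bounded on quasicompact sets. Increase $n_0$, apply Lemma \ref{Approx} to each $s_a$, and let $W$ be the set of common zeros of the resulting sections. Then $W\subset U$, and (a) holds since $\omega$ is ample.
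\end{proof}

\begin{lem}\label{Lefschetz} Let $W$ be as in Definition \ref{Good}, and let $\mathcal{F}$ be a local system of $\F_\ell$-vector spaces on $X_{n_0}$ with finite monodromy. Then $H^i(X_{n_0},\mathcal{F})\to H^i(W,\mathcal{F})$ is injective for $i<r$.
\end{lem}

\begin{proof} We may assume that $\mathcal{F}$ has finite rank. By (a) and Artin's theorem, $X_{n_0}\setminus W$ has cohomological dimension at most $2d-r$. By Poincar\'e duality, $H^i_c(X_{n_0}\setminus W,\mathcal{F})=0$ for $i<r$.
\end{proof}

\section{Calculation of the monodromy on small polydiscs}

Let $U$ be an affinoid which is \'etale over a chart. The $\partial_\nu$ are commuting bounded derivations of $\cO(U)$. Let $D(s)$ be the polydisc $|t_1|,\ldots,|t_d|\leq|p|^s$. For large $s_0$, the formula $\Phi^\ast f=\exp(\sum t_\nu\partial_\nu)f$ defines a morphism
\[
\Phi:U\times D(s_0)\longrightarrow U\ ,
\]
with $\Phi(x,0)=x$ and $\Phi^\ast T_\nu=T_\nu\exp(t_\nu)$.

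Let $x\in U(C')$, and let $\tilde x\in X_\infty(C')$ have the same image in $X_0$. Write
\begin{equation}\label{Matrix}
p^{c_0}\theta_{\tilde x}(\partial_\nu)=\sum\nolimits_ja_{\nu j}e_j\ ,
\end{equation}
where $c_0$ depends only on $U$ and is so large that always $a_{\nu j}\in p^2\cO_{C'}$. On the closed unit polydisc $D$ over $C'$, with coordinates $w_1,\ldots,w_d$, we have the characters
\begin{equation}\label{Lambda}
\lambda_j=\kappa\Big(\exp\big(\sum\nolimits_\nu a_{\nu j}w_\nu\big)\Big):\pi_1(D)\longrightarrow\Z_p\ .
\end{equation}

\begin{prop}\label{Monodromy} Let $m\geq1$, and let $n$ be large in terms of $U$ and $m$. Pull back the torsor $X_\infty$ along
\[
D\longrightarrow U\ ,\quad w\longmapsto\Phi(x,p^{n+c_0}w)\ .
\]
Then its monodromy, based at $\tilde x$, takes values in $K(n)$, and is congruent to $\prod_jg_j^{\lambda_j}$ modulo $K(n+m)$.
\end{prop}

\begin{proof} We write $O(p^a)$ for a quantity of norm at most a constant times $|p|^a$, with a constant independent of $n$, $C'$ and $\tilde x$. Let $\rho:\pi_1(D(s_0))\to\mathrm{GL}(\fk)$ be the monodromy of $\mathbb{L}$ along $\Phi(x,\cdot)$. We will show that on $D(n)$, for large $n$,
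\begin{equation}\label{Goal}
\rho=1+\sum\nolimits_j\kappa\Big(\exp\big(p^{-c_0}\sum\nolimits_\nu a_{\nu j}t_\nu\big)\Big)\ad e_j+O(p^{7n/6})\ .
\end{equation}
Replacing $n$ by $n+c_0$ and taking logarithms then gives the proposition, as $\ad$ is injective.

Suppose that $\rho\equiv1\bmod p^k$ on $D(s)$. Then $(\rho-1)/p^k$ is a homomorphism modulo $p^k$. The Picard group of $D(s)$ is trivial, so Kummer theory gives a matrix of units $u=(u_{ab})$ on $D(s)$ with $u_{ab}(0)=1$ and
\begin{equation}\label{Kummer}
\rho\equiv1+p^k\kappa(u)\mod p^{2k}\ .
\end{equation}
Here and below, $\kappa$ and $\log$ are applied to $u$ entry by entry. Each $u_{ab}$ is a power series in the $t_\nu/p^s$ with integral coefficients. For $1\leq l\leq k$, it is congruent to $1$ modulo $p^{l+2}$ on $D(s+l+2)$, hence a $p^l$-th power. Thus $\rho\equiv1\bmod p^{k+l}$ on $D(s+l+2)$. Starting from $k=1$ on $D(s_0)$, we find that $\rho\equiv1\bmod p^k$ on $D(s_0+k+2\lceil\log_2k\rceil)$. For large $n$, we therefore have \eqref{Kummer} with
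\[
k=\lfloor 2n/3\rfloor\ ,\quad s=\lfloor3n/4\rfloor\ .
\]

We now determine the linear term of $u$, by a first order version of Faltings' correspondence for small representations, \cite{Faltings}. Let $\mathbb{T}\subset D(s)$ be the torus where $|1+t_\nu/p^s|=1$ for all $\nu$; it contains the origin. Let $\Pi$ be its fundamental group and $R$ the completed ring of functions on its universal pro-finite \'etale cover. We use two standard facts.
\begin{itemize}
\item If $f\in R$ and $\gamma f-f=O(p^a)$ for all $\gamma\in\Pi$, then $f\in\cO(\mathbb{T})+O(p^a)$.
\item There is an $\cO(\mathbb{T})$-linear map $H^1(\Pi,R)\to\Omega^1(\mathbb{T})$ sending $\kappa(v)$ to $d\log v$ for every unit $v$. It sends a cocycle of size $O(p^a)$ to a form whose coefficients in the basis $dt_\nu/p^s$ are $O(p^a)$.
\end{itemize}
Indeed, $H^1(\Pi,R^\circ)$ injects into the pro-\'etale cohomology group $H^1(\mathbb{T},\widehat{\cO}^+)$. Up to a kernel and cokernel killed by $p^2$, the latter is free over $\cO(\mathbb{T})^\circ$ on the Kummer classes of the coordinates, by the computation in \cite{ScholzeHodge}, Lemma 5.5. The first fact is the resulting bound on its torsion. For the compatibility with $d\log$, see \cite{ScholzeSurvey}, Proposition 3.23 and Lemma 3.24.

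The pullback of $\widetilde{V}$ has monodromy $\kappa_\nu=\kappa(\exp t_\nu)=O(p^s)$, which lies in $\Delta$. So the $\Theta_\nu$ pull back to matrices over $\cO(\mathbb{T})$, and $A$ pulls back to a matrix over $R$, with
\[
\rho(\gamma)\,\gamma(A)=A\exp\Big(\sum\nolimits_\nu\kappa_\nu(\gamma)\Theta_\nu\Big)\ .
\]
By quasicompactness, $A$, $A^{-1}$ and the $\Theta_\nu$ are $O(1)$. Hence $\gamma(A)-A=O(p^k)$. By the first fact, $A=(1+B)A_0$, where $A_0$ is an invertible matrix over $\cO(\mathbb{T})$ and $B=O(p^k)$. Inserting this and \eqref{Kummer}, we get
\[
p^k\kappa(u)(\gamma)+\gamma(B)-B-\sum\nolimits_\nu\kappa_\nu(\gamma)A_0\Theta_\nu A_0^{-1}=O(p^{2k})\ .
\]
The left side is a cocycle. Apply the second fact and evaluate at the origin. Since $A_0\Theta_\nu A_0^{-1}=A\Theta_\nu A^{-1}+O(p^k)$, this gives
\[
p^k\frac{\partial\log u}{\partial t_\nu}(0)=\ad\theta_{\tilde x}(\partial_\nu)+O(p^{2k-s})\ .
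\]
On $D(n)$, the series $\log u$ differs from its linear term by $O(p^{2(n-s)})$. So there
\[
p^k\log u=\sum\nolimits_\nu t_\nu\ad\theta_{\tilde x}(\partial_\nu)+O(p^{n+2k-s})+O(p^{k+2(n-s)})\ .
\]
Both errors, and the error $O(p^{2k})$ in \eqref{Kummer}, are $O(p^{7n/6})$. For small functions $f$, the character $\kappa(\exp f)$ is $\Z_p$-linear in $f$, and it is $O(p^a)$ if $f$ is. This proves \eqref{Goal}.
\end{proof}

\section{The cohomology of a polydisc: Case $\ell\neq p$}

\begin{lem}\label{DiscEll} Let $\ell\neq p$, and let $\psi:\Z_p\to\overline{\F}_\ell^\times$ have order $p^m>1$. Let $\beta_1,\ldots,\beta_d\in p^2\cO_{C'}$ with $\max|\beta_\nu|\geq|p|^m$. Then the local system $\psi\circ\kappa(\exp(\sum\beta_\nu w_\nu))$ on $D$ has no cohomology.
\end{lem}

\begin{proof} After a linear change of coordinates, $\sum\beta_\nu w_\nu=\beta w_1$ with $|\beta|\geq|p|^m$. The Kummer cover of degree $p^m$ is the product of a polydisc with the subgroup $\{|T^{p^m}-1|\leq|\beta|\}$ of $\mathbb{G}_m$. It is a finite disjoint union of polydiscs, so its cohomology is concentrated in degree $0$. This subgroup contains the disc $\{|T-1|\leq|\zeta_p-1|\}$. Thus $\zeta_p$ acts trivially on the set of components, and no faithful character of $\mu_{p^m}$ occurs in the cohomology.
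\end{proof}

\section{The cohomology of a polydisc: Case $\ell=p$}

Fix $\varpi\in C^\flat$ with $\varpi^3=(\epsilon-1)^2$, and put $b=\varpi^\sharp$. Then
\[
|p|^{p/(p-1)}<|b|<|p|^{1/(p-1)}\ ,
\]
and $C^\flat$ is the completed algebraic closure of $\F_p((\varpi))$. For $u$ in a perfectoid field over $C^\flat$, we have
\begin{equation}\label{Sharp}
|u-1|\leq|\varpi|\iff|u^\sharp-1|\leq|b|\ ,
\end{equation}
and likewise with equality on both sides. To see this, put $v=(u^{1/p})^\sharp-1$. If $|u|\leq1$, then $v\equiv((u-1)^{1/p})^\sharp\bmod p$. Moreover $|(1+v)^p-1|$ equals $|v|^p$ if $|v|>|p|^{1/(p-1)}$, and is at most $|p|^{p/(p-1)}$ otherwise. We also recall that $\log$ is an isometry on the disc $|T-1|\leq|b|$.

Let $\mathcal{E}$ be a local system of $\cO_{C^\flat}/\varpi^N$-modules with finite monodromy on a rigid space over $C'$. Its stalks need not be finitely generated. Put
\[
\mathcal{E}^+=\mathcal{E}\otimes_{\cO_{C^\flat}}\widehat{\cO}^{\flat+}\ .
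\]
A power of Frobenius identifies $\widehat{\cO}^{\flat+}/\varpi^N$ with a quotient of $\cO^+/p$, so $\mathcal{E}^+$ comes from the \'etale site.

\begin{lem}\label{Almost} \emph{(i)} On a proper rigid space $W$ over $C$, the map $H^i(W,\mathcal{E})\to H^i(W,\mathcal{E}^+)$ is an almost isomorphism.

\emph{(ii)} If $\mathcal{E}$ becomes constant, with stalk $E$, on an affinoid perfectoid pro-finite \'etale Galois cover $\Spa R$ with group $\Pi$, then the cohomology of $\mathcal{E}^+$ is almost isomorphic to $H^\ast(\Pi,E\otimes R^{\flat\circ})$.
\end{lem}

\begin{proof} By the Hochschild--Serre spectral sequence, it suffices to consider constant $\mathcal{E}$, and in (ii) to compute its cohomology on $\Spa R$. Every $\cO_{C^\flat}/\varpi^N$-module is a filtered colimit of finite sums of modules $\cO_{C^\flat}/f$. For these, (i) is the primitive comparison theorem, \cite{ScholzeSurvey}, Theorem 3.17, and (ii) is almost acyclicity, \cite{ScholzeHodge}, Lemma 4.10.
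\end{proof}

Let $S$ be a perfectoid $C^\flat$-algebra, with untilt $S^\sharp$ over $C$. Let $\chi_1,\ldots,\chi_h\in1+\varpi S^\circ$. By \eqref{Sharp}, we may define
\begin{equation}\label{Xi}
\xi_j=b^{-1}\log\chi_j^\sharp\in S^{\sharp\circ}\ .
\end{equation}

\begin{prop}\label{DiscP} Let $a_{\nu j}\in p^2\cO_{C'}$ and $\beta_\nu=\sum_ja_{\nu j}\xi_j$. Assume that $\max_\nu|\beta_\nu|\geq\delta>0$ at all rank one points of $S^\sharp\widehat\otimes_CC'$. Let $E$ be an $S^\circ/\varpi^N$-module, and let $\mathcal{E}$ be the local system on $D$ with stalk $E$ and monodromy $\prod_j\chi_j^{\lambda_j}$, with $\lambda_j$ as in \eqref{Lambda}. Then $H^\ast(D,\mathcal{E}^+)$ is killed by $\varpi^c$, where $c$ depends only on $p$, $d$ and $\delta$.
\end{prop}

\begin{proof} Adjoin compatible $p$-power roots of the $\exp(\beta_\nu)$ to $S^\sharp\widehat\otimes_CC'$, and let $S'$ be the tilt of the resulting perfectoid algebra. We get elements $\eta_\nu\in1+S'^{\circ\circ}$ with $\log\eta_\nu^\sharp=\beta_\nu$. By almost purity, $S'^\circ/\varpi^N$ is almost faithfully flat over $(S^\circ\otimes\cO_{C'^\flat})/\varpi^N$. So we may replace $E$ by $E\otimes_{S^\circ}S'^\circ$ and form all tensor products over $\cO_{C'^\flat}$.

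First we simplify the monodromy. Let $\widehat{D}$ be the universal pro-finite \'etale cover of $D$, and let $\widehat{D}\times_{C'}\Spa S'^\sharp=\Spa R$; both are affinoid perfectoid. Choose functions $v_j$ and $T_\nu$ on the tilt of $\widehat{D}$ with
\[
v_j^\sharp=\exp\big(\sum\nolimits_\nu a_{\nu j}w_\nu\big)\ ,\quad T_\nu^\sharp=\exp(bw_\nu)\ ,
\]
and put $\mu_\nu=\kappa(\exp(bw_\nu))$. On the relative Fargues--Fontaine curve of $R^\flat$, the map $u\mapsto\log[u]$ identifies $1+R^{\flat\circ\circ}$ with $H^0(\cO(1))$. The value of $\log[u]$ on the divisor $\Spa R$ is $\log u^\sharp$, and this divisor is the zero locus of $\log[\epsilon]$. For these facts, see \cite{FS}, Propositions II.2.2 and II.2.3. The section
\[
\sum\nolimits_j\log[v_j]\log[\chi_j]-\sum\nolimits_\nu\log[T_\nu]\log[\eta_\nu]
\]
of $\cO(2)$ vanishes on $\Spa R$, by the definition of the $\beta_\nu$. It is therefore equal to $\log[\epsilon]\log[y]$ for a unique $y\in1+R^{\flat\circ\circ}$. An element $\gamma\in\pi_1(D)$ multiplies $v_j$ by $\epsilon^{\lambda_j(\gamma)}$ and $T_\nu$ by $\epsilon^{\mu_\nu(\gamma)}$, whence
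\[
\gamma(y)=y\prod\nolimits_j\chi_j^{\lambda_j(\gamma)}\prod\nolimits_\nu\eta_\nu^{-\mu_\nu(\gamma)}\ .
\]
Multiplying by $y$ and using Lemma \ref{Almost}(ii), we may replace the monodromy $\prod\chi_j^{\lambda_j}$ by $\prod\eta_\nu^{\mu_\nu}$.

The new local system is constant on the $\Z_p^d$-cover given by the $\mu_\nu$. This cover is the rational subset $|T_\nu^\sharp-1|\leq|b|$ of the perfectoid torus. By \eqref{Sharp}, its tilt is the perfectoid polydisc with coordinates $x_\nu=(T_\nu-1)/\varpi$. Hence we have to bound the exponent of
\[
H^\ast(\Z_p^d,E\otimes P)\ ,\quad P=\cO_{C'^\flat}[x_1^{1/p^\infty},\ldots,x_d^{1/p^\infty}]\ .
\]
The generator $\gamma_\nu$ acts on $E$ by $\eta_\nu$, and on $P$ by $T_\nu\mapsto\epsilon T_\nu$.

Let $q$ be a power of $p$, to be chosen below. Put $P_q=\cO_{C'^\flat}[x_1^q,\ldots,x_d^q]$ and
\[
P'=\bigoplus\nolimits_aT^aP_q\subset P\ ,\quad a\in(\Z[\tfrac1p]\cap[0,q))^d\ .
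\]
For $a$ in this range, the $T^a$ span the same $\F_p$-vector space as the $(T-1)^a=(\varpi x)^a$, and the $x^a$ form a basis of $P$ over $P_q$. So the sum is direct, and $\varpi^{dq}P\subset P'$. It thus suffices to treat the modules $E\otimes T^aP_q$, uniformly in $a$. As $|\epsilon-1|=|\varpi|^{3/2}$, we have $\gamma_\nu x_\nu\equiv x_\nu\bmod\varpi^{1/2}$. Therefore $\gamma_\nu=1+\varpi^{q/2}\partial'_\nu$ on $P_q$, with commuting operators $\partial'_\nu$. On $E\otimes T^aP_q$, we get
\[
\gamma_\nu=(1+f_\nu)(1+\varpi^{q/2}\partial'_\nu)\ ,\quad f_\nu=\eta_\nu\epsilon^{a_\nu}-1\ .
\]

Note that $\log(1+f_\nu)^\sharp=\beta_\nu$. If $|f_\nu|\leq|\varpi|^{p^l}$ at some point, then $|\beta_\nu|\leq|p^lb|$ there, by \eqref{Sharp}. Fix $l$ with $|p^lb|<\delta$ and put $u=\varpi^{p^l}$. Then $\max_\nu|f_\nu|>|u|$ at all rank one points. The next lemma is proved like the Brian\c{c}on--Skoda theorem in \cite{HH}.

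\begin{lem} The ideal $I=(f_1,\ldots,f_d)$ of $S'^\circ$ contains $u^{d+1}$.
\end{lem}

\begin{proof} The rational subset where $|f_\nu|\leq|u|$ for all $\nu$ is empty. So the $\varpi$-adic completion of $S'^\circ[f_1/u,\ldots,f_d/u]$ is zero, and $\varpi$ is invertible in this ring. As $1+\varpi S'^\circ$ consists of units, we get $1\in\sum_{k=1}^{k_0}u^{-k}I^k$ for some $k_0$. By induction, $u^M\in I^{M-k_0}$ for all $M\geq k_0$. For a power $q'\geq k_0$ of $p$, it follows that $u^{(d+1)q'}\in I^{dq'}\subset(f_1^{q'},\ldots,f_d^{q'})$. Now take $q'$-th roots in the perfect ring $S'^\circ$.
\end{proof}

Write $u^{d+1}=\sum s_\nu f_\nu$ with $s_\nu\in S'^\circ$, and choose $q>2(d+1)p^l$. On $E\otimes T^aP_q$, the operator $\sum s_\nu(\gamma_\nu-1)$ is the product of $u^{d+1}$ and a unipotent operator commuting with the $\gamma_\nu$. Each $\gamma_\nu-1$ acts as zero on the cohomology of $\Z_p^d$. Hence so does $u^{d+1}$.
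\end{proof}

\section{The vanishing theorem}

We fix a finite cover of $\mathbb{S}$ by good affinoids, with data as in Definition \ref{Good} for each of them.

\begin{thm}\label{Vanishing} \emph{(i)} There are integers $n_1\geq m\geq1$ with the following property. Let $\ell\neq p$ and $n\geq n_1$, and let $\chi:K(n)/K(n+m)\to\overline{\F}_\ell^\times$ have order $p^m$. Let $X'\to X_n$ be a finite \'etale Galois cover whose group is solvable of order prime to $p$. Then $H^i(X',\chi)=0$ for $i<r$.

\emph{(ii)} Let $S$ and $\chi_j$ be as in Section 7. Assume that the map $\xi=(\xi_j)$ defined by \eqref{Xi} sends all rank one points of $S^\sharp$ into one good affinoid $\Xi$. There is a constant $c$ with the following property. Let $N\geq1$, let $n$ be large in terms of $N$, and let $E$ be any $S^\circ/\varpi^N$-module, on which $g_j\in K(n)$ acts by $\chi_j$. Then $\varpi^c$ kills $H^i(X_n,E)$ for $i<r$.
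\end{thm}

In (ii), the action is through $K(n)/K(n+m)$, where $m$ is fixed with $p^m\geq N$. The point is that $c$ does not depend on $N$.

\begin{proof} In case (i), write $\chi(g_j)=\psi(\xi_j)$, with $\psi$ as in Lemma \ref{DiscEll} and $\xi\in\Z_p^h$ primitive, and choose a member $\Xi$ of our cover which contains $\xi$. In both cases, let $\iota$, $n_0$, $W$ and $U$ be the data for $\Xi$. Let $\mathcal{F}$ be the direct image on $X_{n_0}$ of the local system $\chi$ on $X'$, respectively of $E$ on $X_n$. Put $\mathcal{G}=\mathcal{F}$ in case (i) and $\mathcal{G}=\mathcal{F}^+$ in case (ii).

By Lemmas \ref{Lefschetz} and \ref{Almost}(i), the map $H^i(X_{n_0},\mathcal{F})\to H^i(W,\mathcal{G})$ is injective, respectively almost injective, for $i<r$. It factors through $H^i(U,\mathcal{G})$. Cover $U$ by finitely many affinoids lying over charts. By the \v{C}ech spectral sequence, it suffices to show for each finite intersection $U'$ of these that $H^i(U',\mathcal{G})$ vanishes, respectively has bounded exponent, for $i<r$.

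Consider the two maps $U'\times D\to U'$ given by $\Phi_n(x,w)=\Phi(x,p^{n+c_0}w)$ and by the projection $\mathrm{pr}$. Let $\mathcal{G}'$ be $\Phi_n^\ast\mathcal{F}$, respectively $(\Phi_n^\ast\mathcal{F})^+$. The map
\[
\Phi_n^\ast:H^i(U',\mathcal{G})\longrightarrow H^i(U'\times D,\mathcal{G}')
\]
is injective, because restriction to $w=0$ is a left inverse. By the Leray spectral sequence, it remains to show that the stalks of the sheaves $R^k\mathrm{pr}_\ast\mathcal{G}'$ vanish, respectively have bounded exponent.

The stalk at a geometric point $x:\Spa(C',C'^+)\to U'$ is the cohomology of the fibre, \cite{Huber}, Proposition 2.6.1. We may assume $C'^+=\cO_{C'}$. In case (i), this follows from \cite{Huber}, Proposition 8.2.3; in case (ii), the description in Lemma \ref{Almost}(ii) holds for any $C'^+$ and does not depend on it. By Proposition \ref{Monodromy}, the cover $X_n\to X_{n_0}$ splits along $\Phi_n(x,\cdot)$. So does $X'\to X_{n_0}$, since $D$ has no nontrivial cyclic covers of degree prime to $p$. Hence the pullback of $\mathcal{F}$ to $D$ is a direct sum of local systems with monodromy $\psi\circ\sum\xi_j\lambda_j$, respectively $\prod\chi_j^{\lambda_j}$. Here the $a_{\nu j}$ are given by \eqref{Matrix}, for various points $\tilde x$ above $x$. By Definition \ref{Good}(b),
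\[
\max_\nu\Big|\sum\nolimits_ja_{\nu j}\xi_j\Big|\geq|p|^{c_0}\delta\ .
\]
In case (ii), Proposition \ref{DiscP} finishes the proof. In case (i), only finitely many pairs $(\Xi,U')$ occur. We choose $m$ with $|p|^m\leq|p|^{c_0}\delta$ for all of them, choose $n_1$ by Proposition \ref{Monodromy}, and apply Lemma \ref{DiscEll}.
\end{proof}

\begin{cor}\label{PrimeToP} There is an integer $n_2$ such that
\[
H^i(X_{K'^pK(n_2)},\F_\ell)\cong\varinjlim_nH^i(X_{K'^pK(n)},\F_\ell)
\]
for all $i<r$, all $\ell\neq p$ and all open normal subgroups $K'^p\subset K^p$ with solvable quotient of order prime to $p$.
\end{cor}

\begin{proof} Put $X'_n=X_{K'^pK(n)}$. For $n\geq n_1$, we have
\[
H^i(X'_{n+m},\overline{\F}_\ell)=\bigoplus\nolimits_\chi H^i(X'_n,\chi)\ ,
\]
where $\chi$ runs through the characters of $K(n)/K(n+m)$. By Theorem \ref{Vanishing}(i), only those which are trivial on $K(n+m-1)$ contribute. So $n_2=n_1+m-1$ works.
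\end{proof}

\section{Strict transforms of Iwasawa modules}

Fix $n$, and let $\Lambda=\F_p[[K(n)]]$, with maximal ideal $\fm$. Put $t_j=g_j-1$. The graded ring for the $\fm$-adic filtration is the polynomial ring $\F_p[t_1,\ldots,t_h]$, cf. \cite{DDMS}, Theorem 7.24. Commutators in $K(n)$ are $p^n$-th powers, so that
\begin{equation}\label{Commutator}
t_jt_k-t_kt_j\in\fm^{p^n}\ .
\end{equation}
Thus $\Lambda$ is commutative to high order. We use this to localize its modules on a blow-up, in the spirit of the microlocal methods of \cite{AW}.

Let $k_0\subset C^\flat$ be a finite extension of $\F_p((\varpi))$, with ring of integers $\cO_0$, and let $\cO_0[z]=\cO_0[z_1,\ldots,z_h]$. If $p^n\geq N$, we let $K(n)$ act on any $\cO_0[z]/\varpi^N$-module by $g_j\mapsto1+\varpi z_j$. Let $f_0,\ldots,f_q\in\cO_0[z]$ with $f_0=\varpi^e$, and put
\[
B_{j,\alpha}=\cO_0[z,z_j^{-1},u_0,\ldots,u_q]/(u_\alpha-1,\ f_\alpha u_\beta-f_\beta\ (0\leq\beta\leq q))\ .
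\]

\begin{prop}\label{Strict} Assume that $p^n\geq N+2e+2$. Let $M$ be a finitely generated $\Lambda$-module such that $t_j$ is not nilpotent on $\gr M$. Then there are an index $\alpha$, a discrete $B_{j,\alpha}/\varpi^N$-module $E$ and a continuous $K(n)$-equivariant homomorphism $\phi:M\to E$ with $\varpi^{N-1}\phi\neq0$.
\end{prop}

\begin{proof} Put $z_k=t_k/\varpi$ and
\[
\mathcal{R}=\sum_{a\geq0}\varpi^{-a}\cO_0\otimes\fm^a\subset k_0\otimes_{\F_p}\Lambda\ ,\quad\mathcal{M}=\mathcal{R}M\subset k_0\otimes_{\F_p}M\ .
\]
These arise from the Rees ring and the Rees module by the flat base change $\F_p[\varpi]\to\cO_0$. In particular, $\mathcal{M}/\varpi=\cO_0/\varpi\otimes\gr M$, so $z_j$ is not nilpotent on $\mathcal{M}/\varpi$. Modulo any power of $\varpi$, the $\cO_0$-algebra $\mathcal{R}$ is generated by the $z_k$. By \eqref{Commutator}, it is commutative modulo $\varpi^{N+2e}$.

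Lift the $f_\beta$ to elements $\tilde f_\beta\in\mathcal{R}$, with $\tilde f_0=\varpi^e$. The left ideal $J$ which they generate contains all commutators, so it is two-sided. All commutators even lie in $\varpi^NJ^2$. The graded ring $\bigoplus_aJ^a/\varpi^NJ^a$ is generated in degrees $0$ and $1$, and is therefore commutative. It is a quotient of
\[
\cO_0[z][Y_0,\ldots,Y_q]/(f_\alpha Y_\beta-f_\beta Y_\alpha)\ ,
\]
where $Y_\beta$ maps to $\tilde f_\beta$ in degree $1$. Consider the graded module
\[
Q=\bigoplus\nolimits_aJ^a\mathcal{M}/\varpi^NJ^a\mathcal{M}\ .
\]
It is generated by finitely many elements of $M$, placed in degree $0$. It is flat over $\cO_0/\varpi^N$, because the $J^a\mathcal{M}$ are torsion-free.

We claim that $Q[z_j^{-1},Y_\alpha^{-1}]\neq0$ for some $\alpha$. Otherwise all $Y_\alpha$ are nilpotent on $Q[z_j^{-1}]$, so this module vanishes in some degree $a$. Then $z_j^lJ^a\mathcal{M}\subset\varpi J^a\mathcal{M}$ for some $l$. As $\varpi^{ea}\mathcal{M}\subset J^a\mathcal{M}\subset\mathcal{M}$, it follows that $z_j^{l(ea+1)}\mathcal{M}\subset\varpi\mathcal{M}$, a contradiction.

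For such an $\alpha$, let $E$ be the part of degree $0$ of $Q[z_j^{-1},Y_\alpha^{-1}]$, with $u_\beta$ acting as $Y_\beta/Y_\alpha$. The natural map $\phi:M\to E$ factors through $M/\fm^NM$, it is equivariant, and its image generates $E$ over $B_{j,\alpha}$. Since $E$ is nonzero and flat over $\cO_0/\varpi^N$, we have $\varpi^{N-1}\phi\neq0$.
\end{proof}

\begin{lem}\label{Koszul} Let $p^n\geq N$, and let $E$ be an $\cO_0[z,z_j^{-1}]/\varpi^N$-module. Then $\varpi^2$ kills $H^\ast(K(n),E)$.
\end{lem}

\begin{proof} The Koszul resolution of $\F_p$ over $\gr\Lambda$ lifts to a filtered free resolution over $\Lambda$. Hence the cohomology is computed by $E\otimes\bigwedge^\ast\F_p^h$, with a differential $\partial=\varpi\partial_0+\varpi^2\partial_1$, where $\partial_0$ is the Koszul differential of $z_1,\ldots,z_h$. As $z_j$ is invertible, $\partial_0$ has a contracting homotopy $s$. Then $\partial s+s\partial=\varpi v$, where $v\equiv1\bmod\varpi$ is an automorphism. Let $x$ be a cocycle and $y=v^{-1}x$. Since $\varpi v$ commutes with $\partial$, we have $\varpi v\partial y=\varpi\partial x=0$, so $\varpi y$ is a cocycle. Thus $\varpi^2x=\varpi v(\varpi y)=\partial s(\varpi y)$.
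\end{proof}

\section{Finiteness in the tower at $p$}

\begin{proof}[Proof of Theorem A] For $\ell\neq p$, this is Corollary \ref{PrimeToP}. Let $\ell=p$, and write $\widetilde{H}^i=\varinjlim_nH^i(X_n,\F_p)$.

We first bring Theorem \ref{Vanishing}(ii) into a form which matches Proposition \ref{Strict}. For each $j$, let $\mathbb{B}_j$ be the affinoid over $C^\flat$ given by $|z_1|,\ldots,|z_h|\leq1$ and $|z_j|=1$. On its perfection, take $\chi_k=1+\varpi z_k$. By \eqref{Sharp}, $|\xi_j|=1$, so $\xi$ maps the untilt to $\mathbb{S}$. Perfection and tilting preserve the underlying topological space. The preimages of the good affinoids therefore form an open cover of $\mathbb{B}_j$. By \cite{BGR}, Lemma 8.2.2/2, it is refined by a standard rational cover
\[
\mathbb{B}_{j,\alpha}=\{|f_\beta|\leq|f_\alpha|\text{ for all }\beta\}\ ,
\]
where the $f_\beta$ depend on $j$ and generate the unit ideal. Perturb the $f_\beta$ slightly, and multiply them by a common power of $\varpi z_j$. We may then assume that they lie in $\cO_0[z]$, for some $k_0$ as in Section 9. We may also add $f_0=\varpi^e$ with $e$ so large that $\mathbb{B}_{j,0}$ is empty.

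Let $B=B_{j,\alpha}$, and let $S$ be the ring of the perfection of $\mathbb{B}_{j,\alpha}$. The ring
\[
B'=B\otimes_{\cO_0[z]}\cO_{C^\flat}[z_1^{1/p^\infty},\ldots,z_h^{1/p^\infty}]
\]
is faithfully flat over the noetherian ring $B$, so its $\varpi$-power torsion has bounded exponent. The image of its completion $\widehat{B}'$ is a ring of definition of $S$, and $S^\circ$ is bounded. Hence there is a $\widehat{B}'$-linear map $S^\circ\to\widehat{B}'$ whose composite with $\widehat{B}'\to S^\circ$ is multiplication by a power $\varpi^{c'}$. For a $B/\varpi^N$-module $E$, multiplication by $\varpi^{c'}$ on
\[
H^i(X_n,E)\otimes_BB'=H^i(X_n,E\otimes_BB')
\]
thus factors through $H^i(X_n,E\otimes_BS^\circ)$. There are finitely many pairs $(j,\alpha)$. Theorem \ref{Vanishing}(ii) now gives a constant $c$ such that, for every $N$ and all sufficiently large $n$,
\begin{equation}\label{Bound}
\varpi^cH^i(X_n,E)=0\quad\text{for all }i<r\text{ and all }B_{j,\alpha}/\varpi^N\text{-modules }E\ .
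\end{equation}

Suppose that $\widetilde{H}^i$ is infinite for some $i<r$, and take $i$ minimal. Put $N=c+2i+1$. Choose $n$ so large that \eqref{Bound} and Proposition \ref{Strict} apply, and that $K(n)$ acts trivially on the finite groups $\widetilde{H}^k$, $k<i$. The dual $M$ of $\widetilde{H}^i$ is a finitely generated $\Lambda$-module, \cite{CESurvey}. It is infinite, so some $t_j$ is not nilpotent on $\gr M$. Let $\phi:M\to E$ be given by Proposition \ref{Strict}. It is an element of the term $E_2^{0,i}$ of the spectral sequence
\[
E_2^{a,k}=H^a(K(n),\widetilde{H}^k\otimes_{\F_p}E)\Longrightarrow H^{a+k}(X_n,E)\ .
\]
By Lemma \ref{Koszul}, the terms with $k<i$ are killed by $\varpi^2$. So $\varpi^{2i}\phi$ survives all differentials and comes from $H^i(X_n,E)$. By \eqref{Bound}, $\varpi^{N-1}\phi=\varpi^{c+2i}\phi=0$, a contradiction.

Finally, $\widetilde{H}_i(K^p,\Z_p)$ is a compact $\Z_p$-module, and its reduction modulo $p$ injects into the dual of $\widetilde{H}^i$. By Nakayama's lemma, it is finitely generated.
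\end{proof}

\section{The action of the adelic group}

All cohomology groups in this section have coefficients in $\F_\ell$ unless indicated. Let $v\mid p$ be a place at which $G$ is isotropic. Then $G(F_v)$ is generated by unipotent subgroups, \cite{PR}, Theorem 7.6, and so has no nontrivial finite quotient. By Theorem A, it acts trivially on $H^i_{\{p\}}(K)$ for $i<r$. Passing to the limit, it acts trivially on $H^i_\Sigma(K)$ whenever $p\in\Sigma$.

Let $\Sigma_0$ be the finite set of primes below the anisotropic finite places. It is empty unless $G$ is of type $A$, by \cite{PR}, Theorem 6.5. Fix a neat $K=\prod K_p$ such that $K_p$ is pro-$p$ for $p\in\Sigma_0$.

\begin{prop}\label{Uniform} There is an open subgroup $K'\subset\prod_{p\in\Sigma_0}K_p$ which acts trivially on $H^i_\Sigma(K)$ for all $i<r$, all $\ell$ and all sets of primes $\Sigma\supset\Sigma_0$.
\end{prop}

\begin{proof} Let $\Sigma=\Sigma_0$ first. For each $p\in\Sigma_0$, Corollary \ref{PrimeToP} gives an open subgroup $K_p'\subset K_p$ which acts trivially on $H^i_{\Sigma_0}(K)$ for all $\ell\neq p$. Take invariants under the product of the $K'_p$ with $p\neq\ell$. We see that $H^i_{\Sigma_0}(K)$ is a cohomology group at finite level if $\ell\notin\Sigma_0$, and is of the form $H^i_{\{\ell\}}$ if $\ell\in\Sigma_0$. In the second case it is finite by Theorem A, and this concerns only finitely many $\ell$. So one open subgroup $K''$ acts trivially for all $\ell$.

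In general, let $P=\prod_{p\in\Sigma\setminus\Sigma_0}K_p$. It acts trivially on $H^k_\Sigma(K)$ for $k<r$. For these $k$, the $K''$-equivariant spectral sequence
\[
H^a(P,H^k_\Sigma(K))\Longrightarrow H^{a+k}_{\Sigma_0}(K)
\]
has the terms $H^a(P)\otimes H^k_\Sigma(K)$. By induction on $i$, the group $H^i_\Sigma(K)$ has a filtration, of length bounded in terms of $i$, on whose graded pieces $K''$ acts trivially. So $K''$ acts through a group of exponent dividing $\ell^l$, with $l$ bounded. For $\ell\notin\Sigma_0$, the action is thus trivial. For $\ell\in\Sigma_0$, we note that the $\ell^l$-th powers generate an open subgroup of $K''$.
\end{proof}

\begin{proof}[Proof of Theorem B] Let $\Sigma$ be the set of all primes. The common kernel of the actions is closed and normal. It contains $K'$ and all isotropic $G(F_v)$. As the anisotropic $G(F_v)$ are compact, it is open of finite index.
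\end{proof}

\begin{proof}[Proof of Theorem C] Let $v\mid p$, and let $H^k=\varinjlim_{K_v'}H^k(X_{K^vK_v'})$. By Theorem A and the Hochschild--Serre spectral sequence for the other places above $p$, the group $H^k$ is finite for $k<r$. So $G(F_v)$ acts trivially on it. The operator $T$ acts on the spectral sequence $H^a(K_v,H^k)\Rightarrow H^{a+k}(X_K)$, and it suffices to see that $T=\deg T$ on $H^a(K_v,\F_\ell)$.

Put $L=K_v\cap gK_vg^{-1}$. Then $T$ is the pullback along the map $L\to K_v$ given by conjugation by $g^{-1}$, followed by corestriction. By the Cartan decomposition, we may assume that $g$ is the value of a cocharacter at a uniformizer. Let $Z$ be the centralizer of this cocharacter in the reductive model of $G$. The image of $L$ in the special fibre is a parabolic subgroup with Levi factor $Z$, so the index of $Z(\cO_v)$ in $L$ is a supernatural power of $p$. Restriction from $L$ to $Z(\cO_v)$ is therefore injective. As $g$ centralizes $Z(\cO_v)$, the pullback along conjugation equals the usual restriction from $K_v$ to $L$. Hence $T=[K_v:L]=\deg T$.
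\end{proof}

\begin{lem}\label{Profinite} Fix $\ell$, $a$ and $q$. Let $\Sigma$ be finite and nonempty, and let $P$ be a closed subgroup of $\prod_{p\in\Sigma}\mathrm{GL}_q(\Z_p)$. Then $\dim H^a(P,\F_\ell)=O(|\Sigma|^a)$.
\end{lem}

\begin{proof} We claim that there are constants $c_a$, with $c_0=1$, such that $\dim H^a(P,M)\leq c_a\dim M$ for all $p$, all closed $P\subset\mathrm{GL}_q(\Z_p)$ and all finite $\F_\ell[P]$-modules $M$. By passing to a Sylow subgroup, we may assume that $P$ is pro-$\ell$ and $M=\F_\ell$. If $p\neq\ell$, then $P$ is finite, and by Jordan's theorem it has an abelian normal subgroup of rank at most $q$ and of bounded index. If $p=\ell$, then $P\cap(1+\ell^2M_q(\Z_\ell))$ has bounded index and is $\ell$-valued of rank at most $q^2$. Its cohomology has dimension at most $2^{q^2}$, by \cite{Lazard}, V.2.2. This proves the claim.

For general $P$, project successively to the factors. The Hochschild--Serre spectral sequence bounds $\dim H^a(P,\F_\ell)$ by the sum of $\prod_{p\in\Sigma}c_{a_p}$ over all $(a_p)$ with $\sum a_p=a$.
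\end{proof}

\begin{proof}[Proof of Theorem D] Shrink $K$ at the primes in $\Sigma_0$ so that its component there lies in the group of Proposition \ref{Uniform}. We may assume $\Sigma\supset\Sigma_0$. Then $K_\Sigma=\prod_{p\in\Sigma}K_p$ acts trivially on $H^k_\Sigma(K)$ for $k<r$. For an open subgroup $P\subset K_\Sigma$, we have the spectral sequence
\[
H^a(P,H^k_\Sigma(K))\Longrightarrow H^{a+k}(X_{PK^\Sigma})\ .
\]
Taking $P=K_\Sigma$, we get for $k<r$ that
\[
\dim H^k_\Sigma(K)\leq\dim H^k(X_K)+\sum_{a=2}^{k+1}\dim H^a(K_\Sigma)\cdot\dim H^{k+1-a}_\Sigma(K)\ .
\]
By Lemma \ref{Profinite} and induction, $\dim H^k_\Sigma(K)=O(|\Sigma|^{2k})$. For arbitrary $P$, the same spectral sequence now gives
\[
\dim H^i(X_{PK^\Sigma})\leq\sum_{a+k=i}O(|\Sigma|^a)\,O(|\Sigma|^{2k})=O(|\Sigma|^{2i})\ .\qedhere
\]
\end{proof}

\end{document}
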